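\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}
\setlist[itemize]{leftmargin=1.2em}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\omg}{\omega}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\sJ}{\mathsf J}
\newcommand{\hX}{\hat X}
\newcommand{\hh}{\hat h}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{On anomalous dissipation by vortex stretching for axisymmetric flows without swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}

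\begin{abstract}
We construct a finite-energy axisymmetric initial velocity without swirl, with integrable and compactly supported vorticity, for which the unforced three-dimensional Navier--Stokes equations dissipate a prescribed fraction $1-\varepsilon$ of the kinetic energy before time one, along a sequence of viscosities tending to zero. The datum is independent of the viscosity and describes a head-on collision of two vortex rings. The key is a cascade in which stretching passes almost all the energy of a vortex core to a much thinner core inside it.
\end{abstract}

\maketitle

\section{Introduction}

Vortex stretching is commonly held responsible for \emph{anomalous dissipation}, the persistence of energy dissipation as the viscosity tends to zero. We prove that it does produce this effect in the most restrictive class of flows in which it is present. Consider
\begin{equation}\label{eq:NS}
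\rd_tu+u\cdot\nb u+\nb p=\nu\Delta u,\qquad \nb\cdot u=0,\qquad u|_{t=0}=u_0
\end{equation}
in $\bbR^3$. For axisymmetric flows without swirl, $u=u^r(r,z)e^r+u^z(r,z)e^z$, the scalar vorticity $\omg=\rd_ru^z-\rd_zu^r$ solves
\begin{equation}\label{eq:vort}
\rd_t\omg+(u^r\rd_r+u^z\rd_z)\omg=\frac{u^r}{r}\omg+\nu\Big(\rd_r^2+\rd_z^2+\frac1r\rd_r-\frac1{r^2}\Big)\omg .
\end{equation}
Gallay and \v{S}ver\'ak \cite{GS} proved that \eqref{eq:vort} is globally well posed for $\omg_0\in L^1(dr\,dz)$: there is a unique mild solution in $C([0,\infty);L^1)\cap C((0,\infty);L^\infty)$, and it is smooth for $t>0$. We denote its velocity by $u^\nu$.

\subsection{Main result}

\begin{thm}\label{thm:main}
For every $\varepsilon\in(0,1)$ there are a nonzero, divergence-free, axisymmetric field $u_0\in L^2(\bbR^3)$ without swirl and a sequence $\nu_k\to0$ such that
\begin{equation}\label{eq:main}
2\nu_k\int_0^1\nrm{\nb u^{\nu_k}(t)}_{L^2(\bbR^3)}^2\,dt\ \ge\ (1-\varepsilon)\nrm{u_0}_{L^2(\bbR^3)}^2\qquad\text{for all }k .
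\end{equation}
The vorticity $\omg_0$ is integrable, compactly supported in $\{r>0\}$, odd in $z$, and non-negative for $z>0$.
\end{thm}

\begin{rem}
The datum is smooth outside two circles. Some roughness is necessary: if $\omg_0/r$ is bounded and compactly supported, then \eqref{eq:P} below shows that the left side of \eqref{eq:main} is $O(\nu_k)$. We obtain \eqref{eq:main} only along a sequence of viscosities. The proof uses the whole space in an essential way, since the energy is carried far from the axis before it is dissipated.
\end{rem}

\subsection{Dissipation in the inviscid limit}

Anomalous dissipation for \eqref{eq:NS} with a $\nu$-dependent external force was obtained by Bru\`e--De Lellis \cite{BD} and refined in \cite{BCCDS,CP}. Those flows are $2\frac12$-dimensional, and the dissipation comes from a velocity component that is a passive scalar. Jeong--Yoneda \cite{JY} obtained enhanced dissipation without a force, from $\nu$-dependent data. In Theorem \ref{thm:main} there is no force and no passive component, so the energy that is dissipated belongs to the flow that performs the cascade.

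In two dimensions, De Rosa--Park \cite{DP} and Elgindi--Lopes Filho--Nussenzveig Lopes \cite{ELN} showed that there is no anomalous dissipation for finite-energy data with integrable vorticity. Theorem \ref{thm:main} says that the stretching term in \eqref{eq:vort} destroys this conclusion almost completely. For flows without swirl, energy conservation in the limit is known under additional assumptions, which include higher integrability of $\omg_0/r$ \cite{NoSe}. We know of no earlier example of anomalous dissipation in this class.

\subsection{Colliding rings and the cascade}

The sign and symmetry conditions of Theorem \ref{thm:main} describe a head-on collision of vortex rings. For the Euler equations with $\omg_0/r$ bounded, Childress \cite{Ch} conjectured that the vorticity grows at most like $t^{4/3}$. This was proved by Lim--Jeong \cite{LJ}, and the rate is attained by the eroding dipole constructed by del Pino--Juneman--Musso--Wei \cite{DJMW}. Lower bounds for general colliding data are in \cite{CJ,EY,CFQ}. In that class the energy needs infinite time to reach arbitrarily small scales.

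Our mechanism uses the stage of the collision that precedes erosion. A thin ring of circulation $m$, radius $R$ and core size $a$, at height $h\ll R$ above the symmetry plane, has energy close to $\frac{R}{4\pi}m^2\log(h/a)$. According to Dyson \cite{Dy}, it descends while expanding at speed $m/(4\pi h)$. Place at the center of its core a second ring, with $m'\ll m$ and $a'$ so small that $m'^2\log(1/a')$ is comparable to $m^2\log(1/a)$. The energy becomes
\[
\frac R{4\pi}\Big(m^2\log\frac ha+m'^2\log\frac a{a'}\Big).
\]
As $h$ falls to $a$ the first term disappears, so $R$ must increase until the inner ring holds nearly all the energy. The outer core is then stripped away, and the inner ring repeats the process at a far smaller height and a far larger speed. With infinitely many nested rings the durations of these stages are summable. Viscosity eventually stops the cascade, and at that point it absorbs the energy.

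\subsection{The proof strategy}

Three things have to be shown.

First, each ring must survive an enormous number of turnover times in the uncontrolled vorticity of the larger rings. We separate it from them by an empty annulus, and prove that the annulus stays empty by averaging over the fast rotation. The averaging is combined with Marchioro's iteration of mass estimates \cite{Ma,BuCM}.

Second, a ring must keep its inner rings until $h$ is almost $a$. We use an energy defect, made coercive by rearrangement, in the spirit of \cite{BCM,CoJ,Me}. The height is measured with the weight $(r^2+3R^2)z$, for which the anisotropy of the core drops out of the equations of motion.

Third, the last ring must be dissipated. Here we adapt the moment identities of Egamberganov--Yao \cite{EY} and the idea of Cao--Fan--Qin \cite{CFQ} that a mixed moment forces linear escape of the energy. We combine them with a weighted form of the energy inequality for the Lamb dipole \cite{ACJ}. An iterated cascade in vortex collisions was proposed heuristically in \cite{BHP}, by a different mechanism.

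\subsection{Organization of the paper}

In \S\ref{sec:prelim} we collect kernel estimates and define the datum. The key estimate, which controls one ring, is proved in \S\ref{sec:key}, and Theorem \ref{thm:main} follows in \S\ref{sec:proof}. The averaging argument is in Appendix \ref{sec:gap}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

\begin{itemize}
\item All vorticities are odd in $z$ and are regarded as functions on $Q=\{r>0,\,z>0\}$. Integrals are over $Q$ with respect to $dr\,dz$.
\item We write $x=(r,z)$, $y=(r',z')$, $\bar y=(r',-z')$, $d=|x-y|$, $\bar d=|x-\bar y|$ and $(w_1,w_2)^\perp=(-w_2,w_1)$.
\item We set $\sJ\psi=r^{-1}(\rd_z\psi,-\rd_r\psi)$, $\{\psi,f\}=\sJ\psi\cdot\nb f$ and $\Delta_*=\rd_r^2-r^{-1}\rd_r+\rd_z^2$.
\item The cutoff $\chi$ is smooth and non-increasing, with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$.
\item The letter $C$ denotes absolute constants.
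\end{itemize}

\subsection{Axisymmetric Biot--Savart law}

We have $u=\sJ\psi$, where $\psi=\cG\omg=\int\cG(\cdot,y)\omg(y)dy$ and
\[
\cG(x,y)=G(x,y)-G(x,\bar y),\quad G=\frac{\sqrt{rr'}}{2\pi}\cF\Big(\frac{d^2}{rr'}\Big),\quad \cF(s)=\int_0^\pi\frac{\cos\alpha\,d\alpha}{(2-2\cos\alpha+s)^{1/2}} .
\]
The energy is $\cE[\omg]=\frac12\int\omg\,\cG\omg=\frac12\int r|u|^2=\frac1{8\pi}\nrm{u}_{L^2(\bbR^3)}^2$. The function $\cF$ is positive and decreasing. It satisfies $\cF=\frac12\log\frac1s+\log8-2+O(s\log s)$ at $0$ and $\cF=\frac\pi2s^{-3/2}+O(s^{-5/2})$ at $\infty$, and both expansions may be differentiated \cite[\S2]{FS}. By homogeneity it follows that, for $k\ge0$,
\begin{equation}\label{eq:K1}
|\nb_y^k\nb_xG|\le C_k\,r\,d^{-k-1},\qquad |\nb_{x,y}^{k+1}G|\le C_k(r+d)\,d^{-k-1},
\end{equation}
and
\begin{equation}\label{eq:K2}
0\le\cG\le C\min(r,r')\log\Big(1+\frac{2\min(z,z')}d\Big),\quad |\nb_x\cG|\le \frac{Crz'}{d\bar d},\quad |\rd_r\cG|\le\frac{Crz}{d\bar d}.
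\end{equation}
Moreover $G\le Cr\log(2+r/d)$, and for $r\ge1/4$,
\begin{equation}\label{eq:K3}
\Big|\sJ_xG-\frac{(x-y)^\perp}{2\pi d^2}\Big|\le C\Big(1+\log_+\frac1d\Big).
\end{equation}

\begin{lem}\label{lem:sup}
If $0\le\omg\le Ar$, then
\[
\nrm{\sJ\cG\omg}_{L^\infty}\le CA^{1/2}\Big(\int\omg\Big)^{1/4}\Big(\int r^2\omg\Big)^{1/4},\qquad \nrm{\cG\omg}_{L^\infty}\le CA^{1/3}\Big(\int r^2z\,\omg\Big)^{2/3}.
\]
\end{lem}

\begin{proof}
The first bound is due to Feng--\v{S}ver\'ak \cite{FS}. For the second, \eqref{eq:K2} gives $\cG\le Cr'\min(z'/d,\sqrt{z'/d})$. Hence, for any $\lambda>0$,
\[
\cG\le C\lambda r'^2z'+C(\lambda d)^{-1}\mathbf 1_{\{r'd\le1/\lambda\}} .
\]
We have $\int_{\{r'd\le1/\lambda\}}r'd^{-1}dy\le C/\lambda$ uniformly in $x$, as one sees by scaling to $\lambda=1$ and treating $r'\ge d$ and $r'\le d$ separately. Thus $\cG\omg\le C\lambda\int r^2z\,\omg+CA\lambda^{-2}$, and we optimize in $\lambda$.
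\end{proof}

For a non-negative vorticity with velocity $v=\sJ\cG\omg$, integration by parts using $\rd_rv^r+\rd_zv^z=-v^r/r$ gives, as in \cite{EY,CFQ},
\begin{equation}\label{eq:mom}
\begin{split}
\int\omg\,v\cdot\nb(\varphi(r)z)=\int\Big[\Big(\varphi'-\frac\varphi r\Big)(v^r)^2-\varphi'(v^z)^2+z\Big(\frac{\varphi'}r-\varphi''\Big)v^rv^z\Big]\\
-\frac{\varphi(0)}2\int_0^\infty v^z(0,z)^2dz .
\end{split}
\end{equation}

\subsection{Components of a solution}

Let $\omg$ be a solution with smooth compactly supported datum $\sum_j\omg_{j,0}$, where $\omg_{j,0}\ge0$. Its \emph{components} $\omg_j$ solve the linear equation \eqref{eq:vort} with the velocity $u$ of $\omg$ and data $\omg_{j,0}$. They are non-negative and add up to $\omg$. The quantities $\int\omg_j$ and $\nrm{\omg_j/r}_{L^\infty}$ do not increase. For a smooth test function $f$,
\begin{equation}\label{eq:weak}
\frac d{dt}\int f\omg_j=\int(\rd_tf+u\cdot\nb f+\nu\Delta_*f)\,\omg_j-\int_{\rd Q}f\,d\mu_j ,
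\end{equation}
where $\mu_j\ge0$ is the viscous outflow. The total energy $\cE_{\rm tot}=\cE[\omg]$ satisfies $\dot\cE_{\rm tot}=-\cW$, where $\cW=\nu\int r\omg^2$. Nash's inequality (see \cite{FS}), and \eqref{eq:weak} with $f=r^2$ and Cauchy--Schwarz (see \cite{EY}), give
\begin{equation}\label{eq:P}
\Big\Vert\frac{\omg_j}r\Big\Vert_{L^\infty}\le\frac{C}{(\nu t)^{3/2}}\int\omg_{j,0},\qquad \frac d{dt}\Big(\int r^2\omg_j\Big)^{1/2}\le\Big(2\cE_{\rm tot}\Big\Vert\frac{\omg_j}r\Big\Vert_{L^\infty}\Big)^{1/2}.
\end{equation}

\subsection{The initial datum}\label{ssec:datum}

Fix $\theta\in(0,10^{-2})$, small in terms of $\varepsilon$, and then $K_0$, large in terms of $\theta$. Put
\[
\theta_n=2^{-n}\theta,\qquad\gamma_n=\theta_n^2,\qquad E_n=2^{-n}\ \ (n\text{ even}),\qquad E_n=2^{-n}\theta_n\ \ (n\text{ odd}).
\]
Define the core sizes $a_n=e^{-K_n}$ and circulations $m_n$ by
\[
m_n^2K_n=E_n,\qquad K_{n+1}=K_n^2\ \ (n\text{ even}),\qquad m_{n+1}=a_n^{0.9}\ \ (n\text{ odd}).
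\]
The even rings drive the cascade. The odd rings let us stop it, because everything inside an odd ring has polynomially small circulation.

Let $x_0=(1,\frac1{10})$. Choose smooth functions $0\le g_j\le1$, radial about $x_0$, with $\int g_j=\pi a_j^2$ and support in $\{a_{j+1}^{1/3}\le|x-x_0|\le a_j+a_{j+1}^{1/3}\}$. Set
\[
\omg_{j,0}=A_j\,r\,g_j,\qquad A_j=\frac{m_j}{\pi a_j^2},\qquad \omg_0=\sum_{j\ge0}\omg_{j,0}.
\]
Then $\int\omg_{j,0}=m_j$ and $\cE[\omg_{j,0}]\le CE_j$. So the series converges in $L^1$, the velocities converge in $L^2(\bbR^3)$, and $\frac1{8\pi}\le\cE[\omg_0]\le\frac12$.

Until the last step of the proof we fix an odd $N$, take
\[
\nu=a_N^{2.9},\qquad \tau_0=a_N^{20},
\]
and consider, for $t\le1$, the smooth solution with datum $\sum_{j\le N'}\omg_{j,0}$, where $N'>N$. All bounds will be uniform in $N'$. We merge the components $N,\dots,N'$ into one, $\omg_N=\omg_N'+\omg_N''$. Here $\omg_N'\le A_Nr$ is the original $N$-th component, and $\int\omg_N''\le2a_N^{0.9}$.

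\begin{lem}\label{lem:layer}
For $t\le\tau_0$, each component is obtained from its initial value by moving mass a distance at most $a_N^{2.5}$, apart from a part of mass at most $e^{-1/a_N}$. Moreover $\int_0^{\tau_0}\nrm u_{L^\infty}dt\le1$, and for $t\ge\tau_0/4$,
\[
\nrm{\omg/r}_{L^\infty}\le a_N^{-35},\qquad \int r^2\omg\le a_N^{-5},\qquad\nrm u_{L^\infty}\le a_N^{-20}.
\]
\end{lem}

\begin{proof}
The last three bounds follow from \eqref{eq:P} and Lemma \ref{lem:sup}. The same estimates give $\int r^2\omg\le C$ on $[0,\tau_0]$, and so $\int_0^{\tau_0}\nrm u_{L^\infty}\le C\nu^{-3/4}\tau_0^{1/4}\le a_N^{2.8}$. By \eqref{eq:weak}, each component is proportional to the law of the diffusion $dx=(u-\nu r^{-1}e^r)dt+\sqrt{2\nu}\,dW$ killed on $\rd Q$. Since $\sqrt{\nu\tau_0}\le a_N^{11}$, the first claim follows from the Gaussian tail of $W$.
\end{proof}

\section{The key estimate}\label{sec:key}

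\subsection{Setting and statement}

Fix a level $n\le N$ and write $a,K,\gamma$ for $a_n,K_n,\gamma_n$. Let $B=1/a_{n-1}$ if $n\ge1$, and $B=K_0$ if $n=0$. We use two kinds of constants:
\begin{itemize}
\item $f\lesssim g$ and $f=O(g)$ allow a constant $(2^n/\theta)^C$. The letter $c$ denotes the reciprocal of such a constant.
\item $f\preceq g$ and $f=O_B(g)$ allow a constant $B^C$. A quantity is \emph{negligible} if it is $O_B(a^{10})$.
\end{itemize}
We have $K+1/m_n\preceq1$. For any fixed $C$, if $K_0$ is large, then for all $n$,
\[
\exp\big((2^n/\theta)^C\big)\le B,\qquad(2^n/\theta)^C\le K^{1/10},\qquad B^C\le a^{-\gamma/100},\qquad a_{n+1}\le a^C .
\]

Split $\omg$ into the \emph{ring} $\Omega=\sum_{j\ge n}\omg_j$ and the \emph{background} $b=\sum_{j<n}\omg_j$. Let $M_n$ be the initial mass of $\Omega$. We work in \emph{normalized units}, in which $(\omg,t,\nu)$ is replaced by $(\omg/M_n,M_nt,\nu/M_n)$. Then $\Omega$ has initial mass one, $b\preceq r$, and $\cE_{\rm tot}+\int(1+r^2)b\preceq1$. By Lemma \ref{lem:sup} the velocity of $b$ is $O_B(1)$, and by Cauchy--Schwarz $\int b|u|\preceq1$.

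Background vorticity that is carried far from the axis will be counted with the ring. Let $R_*=B^{C_*}$, with $C_*$ chosen in Step 1 below. Let $\zeta(r)$ be smooth and non-decreasing, equal to $a^{2000}$ for $r\le R_*/2$ and to $1$ for $r\ge R_*$, with $|\zeta'|+|\zeta''|\preceq\zeta$. Put
\[
\omg^\sharp=\Omega+\zeta b,\qquad b^\flat=(1-\zeta)b,\qquad\psi^\sharp=\cG\omg^\sharp,\qquad\psi^\flat=\cG b^\flat,\qquad F=\sJ\psi^\flat ,
\]
and $\cE^\sharp=\cE[\omg^\sharp]$, $\cE^\flat=\cE[b^\flat]$. Since $b^\flat\preceq1$, the field $F$ is bounded and log-Lipschitz. Hence
\begin{equation}\label{eq:F}
|F|\preceq1,\qquad|F(x)-F(y)|\preceq d+a^{100},\qquad|F^z|\preceq z+a^{100},\qquad\psi^\flat\preceq rz .
\end{equation}
From \eqref{eq:weak} and \eqref{eq:K2} we also obtain
\begin{equation}\label{eq:flat}
|\dot\cE^\flat|\preceq1,\qquad\int_{\{r\le R_*\}}z\,b\,|\sJ\cG\omg'|\preceq\int z\,\omg'\quad\text{for every }\omg'\ge0 .
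\end{equation}

The center $X=(R,h)$ of the ring is defined by
\begin{equation}\label{eq:center}
\int\chi\Big(\frac{|x-X|}h\Big)(r^2-R^2)\,\Omega=\int\chi\Big(\frac{|x-X|}h\Big)(z-h)\,\Omega=0 .
\end{equation}
Let $U$ be the disc of radius $h/4$ about $X$. We define the \emph{core} and the \emph{leak} by
\[
\omg_c=\Omega\mathbf 1_U,\qquad m_c=\int\omg_c,\qquad\omg_L=\omg^\sharp-\omg_c .
\]
By the implicit function theorem, $X(t)$ is defined and $C^1$ as long as $1-m_c$ is small. With $\phi=(r^2+3R^2)z$, put
\[
\hh=\frac1{4R^2}\int\phi\,\omg^\sharp,\qquad\hX=(R,\hh),\qquad J=\int\phi\,\omg_L .
\]
The spreading of the ring is measured by
\[
\Lambda=\iint\log_+\frac d{4a}\,\omg_c(x)\omg_c(y)+(1-m_c)\log\frac ha,\qquad q=\frac1{h^2}\int|x-X|^2\omg_c+1-m_c .
\]

Let $\sigma_n=\iint\log\frac1d\,\bar\omg(x)\bar\omg(y)$, where $\bar\omg=\sum_{j=n}^NA_j\mathbf 1_{\{|x-x_0|<a_j\}}$ in the original units, and let $\sigma_{N+1}=0$. Then
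\begin{equation}\label{eq:sigma}
\sigma_n-\sigma_{n+1}=E_n(1+O(K^{-1/2})),\qquad M_n^2K=E_n(1+O(K^{-1/2})).
\end{equation}
With $\sigma=\sigma_n/M_n^2$, the energy of an intact ring and the \emph{defect} are
\[
H(R,h)=\frac R{4\pi}\Big(\sigma+\frac32\log R+\log8-2-\cF\Big(\frac{4h^2}{R^2}\Big)\Big),\qquad\cD=H(\hX)-\cE^\sharp .
\]
We consider $\hX$ in the rectangle
\[
\mathcal R_n=\Big[\frac12+2^{-n-2},\,(2^n/\theta)^6\Big]\times\Big[h_n^{\rm end},\,\frac14-2^{-n-3}\Big],
\]
where $h_n^{\rm end}=a^{1-\gamma}$ if $n$ is even or $n=N$, and $h_n^{\rm end}=a^{0.4}$ otherwise. There,
\begin{equation}\label{eq:H}
\begin{gathered}
H=\frac R{4\pi}\big(\sigma+\log h+O(1)\big),\qquad K\lesssim\rd_RH\lesssim K,\qquad R\rd_RH+h\rd_hH=H+\frac{3R}{8\pi},\\
\frac1h\lesssim\rd_hH=\frac R{4\pi h}(1+O(h)),\qquad\rd_h^2H=-\frac R{4\pi h^2}(1+O(h)).
\end{gathered}
\end{equation}

\emph{Phase I} runs from time $\tau_0$ until $\hh$ first equals $a^{0.4}$, and \emph{Phase II} is the time after that. Finally, let
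\[
\rho_1=a^{0.44},\qquad\rho_2=a^{0.41},\qquad\delta=a^{0.95}\ \ (n<N),\qquad\delta=a^{0.9}\ \ (n=N).
\]

\begin{prop}\label{prop:key}
The center can be continued from time $\tau_0$ as long as $\hX\in\mathcal R_n$. During this time the following hold.
\begin{enumerate}[label=\rm(\alph*),leftmargin=2em]
\item In Phase I, $\Lambda+|\cD|\preceq\delta$, $\int(1+|x|^3)\,\omg_L\preceq a^{1000}$, and
\begin{equation}\label{eq:gap}
\int_{\{\sqrt R|x-\hX|\le\rho_1\}}\Omega\ge1-a^{1000},\qquad\int_{\{\sqrt R|x-\hX|\le\rho_2\}}b\le a^{1000}.
\end{equation}
\item In Phase II, $h(\Lambda+|\cD|)+J\preceq a^{1+\gamma}$. If $n=N$, then also $\Omega\preceq a^{-2}r$.
\item We have $|\hh-h|\lesssim a$. If $n<N$, then level $n+1$ is in Phase I and its center $X_{n+1}$ satisfies $|X_{n+1}-X|\lesssim a$.
\item $\dot R\ge c/h+F^r(\hX)$ and $\dot{\hh}\le-cK+F^z(\hX)$.
\item $\int\cW\,dt\preceq a^{1/2}$.
\end{enumerate}
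\end{prop}

\subsection{Proof of Proposition \ref{prop:key}}

We argue by downward induction on $n$ and by continuity in time. We assume that $|\hh-h|\le Ba$, that level $n+1$ (if $n<N$) is in Phase I inside $\mathcal R_{n+1}$, and that
\begin{equation}\label{eq:boot}
\begin{aligned}
&\text{in Phase I:}&&\Lambda\le a^{-0.01}\delta\ \text{ and \eqref{eq:gap} holds};\\
&\text{in Phase II:}&&h\Lambda+J\le a^{1+\gamma/2}\ \text{ and }\ |\cD|\le1 .
\end{aligned}
\end{equation}
We shall improve each of these assumptions. They hold at time $\tau_0$ by Lemma \ref{lem:layer}. That lemma also gives $|\cD(\tau_0)|\preceq\delta$, since $g_j$ differs from the indicator of a disc by $O(a_ja_{j+1}^{1/3})$ in $L^1$. To treat the two phases together, set
\[
\eta=\delta\ \ \text{in Phase I},\qquad\eta=a^2/h^2+a^{2/3}\ \ \text{in Phase II}.
\]

\step{Step 1: consequences of the assumptions.}
\emph{Inner levels.} By induction, for each $j>n$ the component $\omg_j$ lies within $a_j^{0.4}$ of $X_j$, apart from a piece whose integral against $1+|x|^3$ is at most $a_j^{999}$. This piece is bounded by $a_j^{-36}r$. By Lemma \ref{lem:sup}, such pieces have negligible velocity, stream function, logarithmic potential and moments. They contribute negligibly to every integral below, and we do not mention them again. The rest of $\sum_{j>n}\omg_j$ lies within $a^{100}$ of $X_{n+1}$.

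\emph{Far field.} In Phase I, the previous paragraph, \eqref{eq:gap} and Lemma \ref{lem:sup} give $|u|\preceq1$ for $|x|\ge R_1:=(2^n/\theta)^7$. This bound does not depend on $R_*$. Test \eqref{eq:weak} with a smooth version of $\exp(K(|x|-R_1-B^Ct)_+)$, using Lemma \ref{lem:layer} before time $\tau_0$. We get $\int e^{K(|x|-B^C)}\omg\preceq1$. Choose $C_*$ so that this implies $\int_{\{|x|\ge R_*/2\}}(1+|x|^3)\omg\le a^{2000}$. Then $\int(1+|x|^3)\omg_L\preceq a^{1000}$, so in Phase I the leak is negligible in the same sense as above.

\emph{The core.} By the definition of $\Lambda$, there is $X_0\in U$ with $\int\log_+(|x-X_0|/4a)\,\omg_c\le2\Lambda$. In particular, all but $C\Lambda$ of the mass lies within $8a$ of $X_0$. Also,
\[
\int|x-X_0|\,\omg_c+h(1-m_c)\lesssim a .
\]
In Phase II this holds because $h\Lambda\le a$, and in Phase I because of \eqref{eq:gap} and $\rho_1\Lambda\le a$. Now \eqref{eq:center} gives $|X-X_0|\lesssim a$. Since $\log(h/a)\gtrsim K$, we obtain
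\begin{equation}\label{eq:core}
\int|x-X|\,\omg_c\lesssim a,\qquad q\lesssim\frac{a^2}{h^2}+\frac\Lambda K,\qquad\text{and in Phase I}\quad h^2q\lesssim a^2+\rho_1^2\Lambda\lesssim a^{1.77}.
\end{equation}
Thus $q\lesssim\delta$ in Phase I. By \eqref{eq:center}, the first moments of $\omg_c$ about $X$ are $O(h^2q+h(1-m_c))$, and
\begin{equation}\label{eq:hhat}
\hh-h=\frac J{4R^2}+O\big(h^2q+h(1-m_c)\big)=O(a).
\end{equation}

If $n<N$, the inner levels have mass much larger than $\Lambda$. For odd $n$ their mass is at least $a^{0.9}$, while $\Lambda\le a^{0.94}$. For even $n$ it is at least $B^{-C}$, while $\Lambda\le a^\gamma$. Hence $|X_{n+1}-X|\lesssim a$. This proves (c) and keeps level $n+1$ strictly inside Phase I and $\mathcal R_{n+1}$.

The bounds on $\omg_j/r$ give $\int\log_+(1/d)\,\omg_n(y)dy\preceq1$ near $U$ and $\iint\log(e/d)\,\omg_c\omg_c\preceq1$. Together with \eqref{eq:core} and (c), this yields
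\begin{equation}\label{eq:curv}
\iint|x-X|\log\frac ed\;\omg_c(x)\omg_c(y)\preceq a .
\end{equation}

\emph{The last level.} Let $n=N$, and use the original units in this paragraph. The function $\xi=\omg_N''/r$ solves $\rd_t\xi+u\cdot\nb\xi=\nu(\rd_r^2+\frac3r\rd_r+\rd_z^2)\xi$, a drift-diffusion equation in $\bbR^5$. Up to the end of Phase I its mass in $\{r\le0.4\}$ is at most $a^{1000}$. Apply the local $L^1$--$L^\infty$ estimate on parabolic cylinders of radius $a^{23}\le\nu/\nrm u_{L^\infty}$. It gives $\xi\le1$ on $\{r\le1/4\}$ for $t\ge\tau_0/2$.

Thus $(\xi-1)_+$ is a subsolution supported in $\{r\ge1/4\}$. There the drift $u-2\nu r^{-1}e^r$ is divergence free in $\bbR^3$, and axisymmetric functions satisfy the two-dimensional Nash inequality $\nrm f_2^2\le C\nrm f_1\nrm{\nb f}_2$. The Nash--Moser iteration gives $(\xi-1)_+\le Ca^{0.9}/(\nu t)$ for $t\ge\tau_0$. Therefore, in Phase I,
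\begin{equation}\label{eq:dens}
\Omega\preceq a^{-2}r/t,\qquad\cW\preceq a^{0.9}/t,\qquad\int\cW\,dt\preceq a^{0.9}\qquad(n=N).
\end{equation}
For $n<N$, level $N$ is in Phase I, so $\int\cW\,dt$ is negligible. We shall see in Step 5 that Phase I lasts at least $B^{-C}$. By the maximum principle, $\omg_n\preceq a^{-2}r$ in Phase II, for every $n$.

\step{Step 2: the defect is coercive.}
In Phase II, Lemma \ref{lem:sup} shows that the part of $\omg_L$ coming from $\omg_n$ has stream function $O_B((J/a)^{2/3})\le1$. Its mass is at most $q$. The stream function of $\zeta b$ is $O_B(a^{2/3})$. By \eqref{eq:K2}, $\cG\omg_c\lesssim1$ outside $U$, and $\cG\omg_c\lesssim z$ for $r\ge R_*/2$. Hence, in both phases,
\begin{equation}\label{eq:leak}
\cE[\omg_L]+|\cE^\sharp-\cE[\omg_c]|\le O(q)+O_B(\eta).
\end{equation}

In the variable $\tilde x=((r^2-R^2)/2R,\,z)$, the measure $\omg_j\,dx$ has density at most $RA_j$. For $x,y\in U$ we have $|\tilde x-\tilde y|\ge\frac34d$ and
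\[
G=\frac R{2\pi}\Big(\log\frac{8R}{|\tilde x-\tilde y|}-2\Big)+O\Big((|x-X|+|y-X|)\log\frac ed\Big).
\]
The error integrates to $O_B(a)$ by \eqref{eq:curv}. Write
\[
\log\frac1s=\log_+\frac{3a}s+\log\frac1{3a}-\log_+\frac s{3a}.
\]
By the Riesz rearrangement inequality and the bathtub principle, the integral of the first term can only increase if each $\omg_j$ is replaced by a uniform disc of its full mass and radius $a_j/\sqrt R$, all with the same center. For $j=N$ we replace $\omg_N'$ and discard $\omg_N''$, at a cost $O_B(\delta)$. For these discs the last term vanishes.

A second-order Taylor expansion gives $\iint G(x,\bar y)\omg_c\omg_c=m_c^2G(X,\bar X)+O(q)$. Adding up, we find
\[
\cE[\omg_c]\le H(R,h)-c\Lambda+O(q)+O_B(\eta).
\]
The term $O(q)$ can be absorbed by \eqref{eq:core}. With $\beta=H(R,\hh)-H(R,h)$, we conclude that
\begin{equation}\label{eq:static}
\cD\ge\beta+c\Lambda-O_B(\eta).
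\end{equation}

\step{Step 3: motion of the center.}
Let $V=\sJ H(\hX)+F(\hX)$. We claim that
\begin{equation}\label{eq:ode}
\dot R=V^r+e_1,\qquad\dot{\hh}=V^z+\cD/R^2+e_2,
\end{equation}
where
\begin{align}
e_1&=\frac{\rd_hH(R,h)-\rd_hH(R,\hh)}R+O\Big(\frac qh\Big)+O_B(q+a),\label{eq:e1}\\
e_2&=O\Big(q+\frac Jh\Big)+O_B(\eta)-\cN .\label{eq:e2}
\end{align}
Here $\cN\ge0$, and $\int\cN\,dt$ over Phase I is negligible.

\emph{Proof of \eqref{eq:e1}.} Let $f=\chi(|x-X|/h)(r^2-R^2)$. Differentiating \eqref{eq:center} gives
\[
2R\dot R=\int\Omega\,u\cdot\nb f+O(q|\dot X|)+O_B(\nu/h).
\]
We split $u$ according to its source.
\begin{itemize}
\item For the kernel $G$ acting on $\Omega$, symmetrize in $x$ and $y$. The result vanishes when both points lie in $U$, because $\{G(\cdot,y),r^2\}=2\rd_zG$ is antisymmetric. Otherwise it is $O(1/h+\log_+(1/d))$ by \eqref{eq:K3}. This contributes $O(q/h)+O_B(q)$.
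\item The reflected kernel contributes $2\rd_hH(R,h)+O(q/h)$, by a second-order Taylor expansion.
\item The field $F$ contributes $2RF^r(\hX)+O_B(q+a)$.
\item By \eqref{eq:K2}, $\zeta b$ contributes $O_B(a)$.
\end{itemize}
The same computation for $z-h$ gives $|\dot h|\le O(1/h+q|\dot X|)+O_B(1)$. Hence $|\dot X|\le O(1/h)+O_B(1)$, and \eqref{eq:e1} follows.

\emph{Proof of \eqref{eq:e2}.} The terms in which a derivative falls on $\zeta$ are controlled by
\begin{equation}\label{eq:source}
\int_{\{R_*/2\le r\le R_*\}}z\,\zeta b\,(1+|u|)\preceq J .
\end{equation}
This follows from \eqref{eq:flat} with $\omg'=\omg_L$, since $F$ and the velocity of $\omg_c$ are $O_B(1)$ there. As $\Delta_*\phi=0$, we obtain
\begin{equation}\label{eq:hdot}
4R^2\dot{\hh}=\int\omg^\sharp u\cdot\nb\phi-2R\dot R\hh+6R\dot R\Big(\int z\,\omg^\sharp-\hh\Big)+O_B(J)-\cN_1,
\end{equation}
where $\cN_1\ge0$ is the outflow through the axis. By \eqref{eq:center}, the bracket is $O(h^2q+J)$, up to a negligible term. By \eqref{eq:F},
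\[
\int\omg^\sharp F\cdot\nb\phi=2R\hh F^r(\hX)+4R^2F^z(\hX)+O_B(a).
\]

It remains to compute the self-interaction. We have
\[
\{\psi,\phi\}=2x\cdot\nb\psi-3\kappa(r)\,r\rd_r\psi,\qquad\kappa(r)=1+R^2/r^2 .
\]
Since $\cG$ is homogeneous of degree one, the symmetrized kernel of the first term is $\cG$. With $s=d^2/(rr')$, the symmetrization of $\kappa\,r\rd_rG$ is
\[
\frac{\kappa(r)+\kappa(r')}{2}\Big(\frac G2-\frac{\cF'(s)(z-z')^2}{2\pi\sqrt{rr'}}\Big)+\frac{\kappa(r)-\kappa(r')}{2}\,\frac{\cF'(s)(r^2-r'^2)}{2\pi\sqrt{rr'}} .
\]
On $U\times U$ this equals
\[
G-\frac R\pi s\cF'(s)+O\big((|x-X|+|y-X|)(1+G)\big),
\]
which is isotropic to leading order. The same formula holds for the reflected kernel, with $\bar s=\bar d^2/(rr')$. Up to $O(|x-X|+|y-X|)$, we have $s\cF'(s)=-\frac12$, and $\bar s\cF'(\bar s)$ equals its value at $x=y=X$. Using \eqref{eq:curv}, \eqref{eq:leak} and \eqref{eq:H}, the core contributes
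\[
-4\cE[\omg_c]-\frac{3R}{2\pi}+6\hh\,\rd_hH+O(q)+O_B(a)=4\cD+2\hh\,\rd_hH-4R\,\rd_RH+O(q)+O_B(\eta),
\]
with the derivatives of $H$ evaluated at $\hX$.

Next consider the cross terms between core and leak, with $x\in U$. If $r'\in[R/2,2R]$, the formula above bounds the symmetrized kernel by $O(1+\cG)$. For other $y$, \eqref{eq:K2} bounds it by $O(1)$, and by $O(z')$ when $r'\ge R_*/2$. So the cross terms are $O(q)+O_B(a)$.

By \eqref{eq:mom} with $\varphi=r^2+3R^2$, the leak contributes $O(\cE[\omg_L])-\cN_2$, where $\cN_2=-3R^2\int\omg_L(\sJ\cG\omg_L)^z\ge0$. Inserting everything in \eqref{eq:hdot} and using \eqref{eq:e1} gives \eqref{eq:e2}, with $\cN=(\cN_1+\cN_2)/4R^2$. In Phase I, $\cN_2$ is negligible. So is $\int\cN_1dt$, as we see by testing \eqref{eq:weak} with $z\chi(2r)$, whose support meets only a negligible part of $\omg^\sharp$.

\step{Step 4: exchange of energy with the background.}
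Let $\psi^0$ be a smooth truncation of $\cG(\cdot,\hX)$ at the level $l=\frac R{4\pi}\log(\hh/a)$. That is, $\psi^0=l+g(\cG(\cdot,\hX)-l)$, where $g(s)=s$ for $s\le0$ and $g$ is constant for $s\ge1$. Put $\ell=\sqrt{a\hh}$. The truncation acts only where $|x-\hX|\preceq\ell$, and $|\nb\psi^0|\preceq1/\ell$ on $\{r\le R_*\}$. Set
\[
\mathcal C=\int b^\flat(\psi^\sharp-\psi^0)=\int\psi^\flat\omg^\sharp-\psi^\flat(\hX)+O_B(\ell^2)=O_B(a),\qquad Y=\cD-\mathcal C .
\]
Since $\cE^\sharp+\mathcal C=\cE_{\rm tot}-\cE^\flat-\int b^\flat\psi^0$, \eqref{eq:weak} and \eqref{eq:source} give
\[
-\frac d{dt}(\cE^\sharp+\mathcal C)=\dot{\hX}\cdot\nb\psi^\flat(\hX)+e_3,
\]
where
\[
e_3=\int b^\flat\{\psi^\sharp-\psi^0,\psi^\flat+\psi^0\}+\Big(\int b^\flat\rd_t\psi^0-\dot{\hX}\cdot\nb\psi^\flat(\hX)\Big)+\cW+O_B(J+\nu).
\]

The term in parentheses is $O_B(\ell|\dot{\hX}|)$. The difference $\cG(\cdot,\hX)-\psi^0$ has zero bracket with $\psi^0$, and its bracket with $\psi^\flat$ contributes $O_B(\ell)$. Also, \eqref{eq:K1}, \eqref{eq:K2} and \eqref{eq:core} give
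\begin{equation}\label{eq:L1}
\int b^\flat\,\big|\sJ(\psi^\sharp-\cG(\cdot,\hX))\big|\preceq a .
\end{equation}
Therefore, in Phase II,
\begin{equation}\label{eq:e3}
|e_3|\preceq\sqrt{a/h}+\ell\cN+\cW .
\end{equation}

In Phase I, the background within $\rho_2/\sqrt R$ of $\hX$ is negligible by \eqref{eq:gap}, and this region contains the truncation. The first and second moments of $\omg_c$ about $\hX$ are $O(a^{1.77})$. So outside that region
\begin{equation}\label{eq:multi}
\big|\sJ(\psi^\sharp-\cG(\cdot,\hX))\big|\preceq a^{1.77}\big(1+|x-\hX|^{-3}\big).
\end{equation}
Hence $\int|e_3|\,dt\preceq a^{1.77}\rho_2^{-2}+\int\cW\,dt\preceq\delta$ over Phase I.

Finally, $\nb(H+\psi^\flat)(\hX)=R(-V^z,V^r)$. The leading terms therefore cancel in the derivative of $Y$, and \eqref{eq:ode} gives
\begin{equation}\label{eq:Y}
\dot Y=\frac{V^r}R\,\cD+R\,(V^re_2-V^ze_1)+e_3 .
\end{equation}

\step{Step 5: Phase I.}
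Here $|e_1|\preceq\delta/h$, $|e_2|\preceq\delta+\cN$, $|V^r|\preceq1/h$, and $|V^z|+|\cD|\preceq1$. Since $\dot R\ge c/h-O_B(1)$ and $R\lesssim1$, we have $\int dt/h\preceq1$. By \eqref{eq:Y}, $\dot Y-(\dot R/R)Y$ is $O_B(\delta)$ in $L^1_t$. So $|Y|\preceq\delta$, and \eqref{eq:static} gives $\Lambda+|\cD|\preceq\delta$. This improves the assumption on $\Lambda$ and proves (d) in Phase I. We record that
\begin{equation}\label{eq:I}
|\dot R|\preceq\frac1h,\qquad|\dot{\hh}|\preceq1+\cN,\qquad\int\frac{dt}h\preceq1,\qquad\int|\dot{\hX}-V|\,dt\preceq a^{0.9}.
\end{equation}
In particular, Phase I lasts at least $B^{-C}$. Lemma \ref{lem:gap} in the appendix improves \eqref{eq:gap}. This completes the proof of (a).

\step{Step 6: Phase II.}
By \eqref{eq:boot}, $he_1$ is tiny and $\dot{\hh}=V^z+O(1)-\cN$. This gives (d). As $F^z(\hX)$ is tiny and $|F^r|\ll1/h$, we have $\dot{\hh}\le-1$ and $\int dt/h\lesssim1$.

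By \eqref{eq:H}, $\beta=\frac R{4\pi}\frac{\hh-h}h(1+O(h+a/h))$. So \eqref{eq:core}, \eqref{eq:hhat} and \eqref{eq:static} give
\begin{equation}\label{eq:coer}
\beta\le Y+O_B(\eta),\qquad\Lambda+Kq+\frac Jh+|\beta|\lesssim Y+O_B(\eta).
\end{equation}
Also, \eqref{eq:e1} reads
\[
e_1=\frac\beta{R\hh}\big(1+O(h+a/h)\big)+O\Big(\frac qh\Big)+O_B(a).
\]
Since $0<-V^z\lesssim K$ and $V^r\approx1/(4\pi h)$, we obtain from \eqref{eq:Y} that
\[
\dot Y\le\frac{|V^z|}{\hh}\,Y+O\Big(\frac{|Y|}h\Big)+O_B\Big(\frac\eta h+\sqrt{\frac ah}+\cW\Big)-\frac ch\,\cN .
\]
The first term on the right is large, but it cancels exactly in the derivative of $\hh Y$. Using $Y\ge-O_B(\eta)$ to discard $\cN$, we get
\begin{equation}\label{eq:gron}
\frac d{dt}(\hh Y)\le O\Big(\frac1h\Big)|\hh Y|+O_B\big(\eta+\sqrt{ah}+h\cW\big).
\end{equation}

For $n<N$ the term with $\cW$ is negligible. For $n=N$, let $P=1+\int(r-R_*)_+^2\,\Omega$. Beyond $R_*$, the velocity differs from that of $\omg_L$ by $O_B(1)$, and $\cE[\omg_L]\preceq a/h$. So, as in \eqref{eq:P},
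\[
\frac d{dt}\sqrt P\preceq1+a^{-1}\sqrt{a/h}.
\]
Since $dt\le|d\hh|$ and $\hh\le a^{0.4}$, this gives $P\preceq a^{-0.6}$. Hence $\cW\preceq\nu a^{-2}P\preceq a^{0.3}$, which completes the proof of (e).

Now $\int(\eta+\sqrt{ah}+h\cW)\,dt\preceq a^2/h+a^{1.06}$, and $\hh|Y|\preceq a^{1.3}$ at the start of Phase II. Gronwall's inequality yields
\[
\hh Y\preceq a^2/h+a^{1.06}\preceq a^{1+\gamma}.
\]
By \eqref{eq:coer} this proves (b) and improves \eqref{eq:boot}. The proof of Proposition \ref{prop:key} is complete. \qed

\section{Proof of the main result}\label{sec:proof}

We shall use the following consequence of \eqref{eq:weak}, \eqref{eq:mom}, \eqref{eq:F} and \eqref{eq:flat}. It holds at all times and needs no concentration. Let $\varphi=1$, or let $n=N$ and $\varphi$ be comparable to $1+r$ with $|\varphi'|+|\varphi''|+|\varphi'/r|\le C$. Then, with $v=\sJ\psi^\sharp$ and $\mathcal M=\int\varphi z\,\omg^\sharp$,
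\begin{equation}\label{eq:M}
\dot{\mathcal M}\le\int\Big[\Big(\varphi'-\frac\varphi r\Big)(v^r)^2-\varphi'(v^z)^2+z\Big(\frac{\varphi'}r-\varphi''\Big)v^rv^z\Big]+O_B(\mathcal M+a^5).
\end{equation}

\subsection{The cascade}

Let $\mathcal H_n=M_n^2H(\hX)$ be the energy of level $n$ in the original units. By \eqref{eq:H},
\begin{equation}\label{eq:Hn}
\mathcal H_n=\frac{R_n}{4\pi}\big(\sigma_n+M_n^2\log\hh_n+O(M_n^2)\big).
\end{equation}

\begin{prop}\label{prop:cascade}
For each $n\le N$, the point $\hX_n$ stays in $\mathcal R_n$ until a time $T_n\le1/2$, in the original units, at which $\hh_n=h_n^{\rm end}$. Moreover,
\[
R_n(T_n)\ge0.99\prod_{j<n}(1-\theta_j),\qquad\mathcal H_n(T_n)\ge\cE_{\rm tot}(\tau_0)\prod_{j\le n}(1-C\theta_j).
\]
\end{prop}

\begin{proof}
No level can leave $\mathcal R_n$ through the right side. Indeed, $\cG\ge0$ gives $\cE^\sharp\le\cE_{\rm tot}$, so $\mathcal H_n\le1$, whereas $\mathcal H_n\ge R_n\gamma_nE_n/8\pi$.

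For $n=0$ there is no background. By Proposition \ref{prop:key}(d), $R_0$ increases and $\hh_0$ reaches $h_0^{\rm end}$ at an original time $O(K_0^{-1/2})$. The bound on $\mathcal H_0$ follows from (a), (b) and (e).

Suppose that the claim holds for some $n<N$. Up to time $T_n$, level $n+1$ is in Phase I by (c). We follow it after $T_n$, as long as it remains in Phase I and in $\mathcal R_{n+1}$. We use the notation and units of level $n$.

\step{Duration.}
On the annulus $a_{n+1}^{0.43}\le|x-X_{n+1}|\le a_{n+1}^{0.42}$, the field $v$ is that of a point vortex of circulation $M_{n+1}/M_n$, up to a small relative error. Therefore
\[
\int\frac{(v^r)^2}r\gtrsim\frac{E_{n+1}}{M_n^2}\gtrsim K .
\]
Apply \eqref{eq:M} with $\varphi=1$. The moment $Z=\int z\,\omg^\sharp$ is $O(a^{0.4})$ at time $T_n$, and so $\dot Z\le-1$. Hence the period under consideration lasts $O(a^{0.4})$, and $Z\lesssim a^{0.4}$ throughout.

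\step{Height.}
If $n$ is even, then $h_{n+1}\preceq Z$, since the inner levels have mass at least $B^{-C}$. Let $n$ be odd, and suppose $h_{n+1}\ge1/20$. The part of $\omg_n$ above height $1/40$ has mass $O(a^{0.4})$, so by \eqref{eq:K1} it induces a velocity $O_B(a^{-0.8})$ at $\hX_{n+1}$. The rest of $\sum_{j\le n}\omg_j$ induces $O_B(1)$. By (d) for level $n+1$, the self-induced downward speed is at least $cE_{n+1}/m_{n+1}\ge ca^{-0.9}$. So $\hh_{n+1}$ is decreasing. In both cases $\hh_{n+1}\le1/10$.

\step{Radius.}
Let $f(r)\ge0$ be non-increasing, with $f'$ supported in $[(1-\theta_n)\bar R,(1-\theta_n/4)\bar R]$, where $\bar R=R_n(T_n)$. In $\frac d{dt}\int f\,\Omega$, the reflected kernel and the outflow give non-positive contributions. The kernel $G$ symmetrizes to
\[
\frac12\Big(\frac{f'(r)}r-\frac{f'(r')}{r'}\Big)\rd_zG=O(1),
\]
and the velocity of $b$ is $O_B(1)$. Hence $\frac d{dt}\int f\,\Omega\preceq\int_{\operatorname{supp}f'}\Omega$.

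Iterate this three times with nested cutoffs. The mass of $\Omega$ in $\{r\le(1-0.9\theta_n)\bar R\}$ is then at most $2\Lambda(T_n)+O_B(a^{1.2})$. This is far less than the mass of level $n+1$. Therefore $R_{n+1}\ge(1-\theta_n)\bar R$.

\step{Energy.}
We have shown that level $n+1$ stays in $\mathcal R_{n+1}$ to the end of its Phase I. Let $S$ be the first time at which $\hh_{n+1}=a_{n+1}^{\gamma_{n+1}}$. By \eqref{eq:sigma} and \eqref{eq:Hn},
\[
\mathcal H_n(T_n)\le\frac{\bar R}{4\pi}\sigma_{n+1}(1+C\theta_n),\qquad\mathcal H_{n+1}(S)\ge\frac{(1-\theta_n)\bar R}{4\pi}\sigma_{n+1}(1-C\theta_n).
\]
For the first inequality, note that the energy left in the $n$-th ring is at most $C\gamma_nE_n\le C\theta_nE_{n+1}$ for even $n$, and at most $CE_n\le C\theta_nE_{n+1}$ for odd $n$.

Now pass to the notation of level $n+1$. After time $S$, (d) and \eqref{eq:F} give $\dot R>0$ and $\dot{\hh}\le-1$. So $\hh$ reaches $h_{n+1}^{\rm end}$ within time $a^\gamma$. On this interval we use
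\begin{equation}\label{eq:split}
\cE_{\rm tot}=\cE^\sharp+\cE^\flat+\int\psi^\flat\omg^\sharp .
\end{equation}
By (e), \eqref{eq:flat} and $\int\psi^\flat\omg^\sharp\preceq\hh$, the energy $\cE^\sharp$ changes by $O_B(a^\gamma)$. By (a) and (b), the same is true of $H(\hX)$. This proves the claim for $n+1$, with $T_{n+1}-T_n\le a_n^{0.3}$.
\end{proof}

\subsection{Dissipation of the last ring}

\begin{prop}\label{prop:diss}
We have $\cE_{\rm tot}(1)\le C\theta$.
\end{prop}

\begin{proof}
We use the notation and units of level $N$, and set $\tau=a^{0.01}$ and $\lambda=a^{-0.98}$. Let
\[
\varphi=2\sqrt{1+r^2}-\sqrt{\lambda^2+r^2}+\lambda .
\]
This weight is comparable to $1+r$ and satisfies
\[
\varphi'\ge\frac r{\sqrt{1+r^2}},\qquad\frac\varphi r-\varphi'\ge\frac{\lambda r}{2(\lambda^2+r^2)},\qquad\Big|\frac{\varphi'}r-\varphi''\Big|\le3r .
\]
At time $T_N$ we have $\mathcal M\lesssim\hh=a^{1-\gamma}$.

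We first bound the mixed term in \eqref{eq:M}. Integration by parts gives $\int zr|v|^2=\int z\psi^\sharp\omg^\sharp$. Since $\omg^\sharp\preceq a^{-2}r$, we have $\psi^\sharp\preceq r\log(2+r)$. Also $\int r^2z\,\omg\preceq1$, by \eqref{eq:mom} with the weight $r^2$. Splitting at $r=a^{-10}$, we find that the mixed term is $O_B(\mathcal M+a^5)$. Thus \eqref{eq:M} gives, on $I=[T_N,T_N+\tau]$,
\begin{equation}\label{eq:mor}
\sup_I\mathcal M+\frac1\lambda\int_I\int_{\{r\le\lambda\}}r|v|^2\,dt\preceq a^{1-\gamma}.
\end{equation}

Next, integration by parts against a cutoff and Hardy's inequality in $r$ give
\[
\int_{\{r\le\lambda/2\}}\psi^\sharp\omg^\sharp\le C\int_{\{r\le\lambda\}}r|v|^2 .
\]
Since $\lambda a^{1-\gamma}\ll\tau$, the left side is at most $1$ for at least half of the times in $I$.

For the remaining region we use the Hardy--Sobolev inequality
\[
\int f^4z^{-2}\le C\Big(\int|\nb f|^2\Big)^2,
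\]
valid for $f$ vanishing on $\rd Q$. It follows from $\sup_rf^2\le2\nrm f_{L^2_r}\nrm{\rd_rf}_{L^2_r}$, the bound $\nrm{f(\cdot,z)}_{L^2_r}^2\le z\nrm{\rd_zf}_{L^2}^2$, and Hardy's inequality in $z$. Apply it to $f=\psi^\sharp/\sqrt r$, for which $\int|\nb f|^2\le2\cE^\sharp$. H\"older's inequality gives
\[
\int_{\{r\ge\lambda/2\}}\psi^\sharp\omg^\sharp\le C\big(\lambda^{-1/2}\mathcal M\big)^{1/2}\Big(\int r\omg^2\Big)^{1/4}(\cE^\sharp)^{1/2}.
\]

Suppose that $\cE^\sharp\ge1$ throughout $I$. Then $\int r\omg^2\ge\lambda/(C\mathcal M^2)$ for half of the times in $I$, and so
\[
\int_I\cW\,dt\ge B^{-C}\nu\tau\lambda\,a^{-2+2\gamma}\ge a^{-0.06}.
\]
This is impossible, because $\cE_{\rm tot}\preceq1$. Hence $\cE^\sharp\le1$ at some time in $I$.

At that time we use \eqref{eq:split}. We have $\int\psi^\flat\omg^\sharp\preceq\mathcal M$ and $\cE^\flat\le\cE^\flat(T_N)+O_B(\tau)$. In the original units, Proposition \ref{prop:cascade} gives $\cE^\flat(T_N)\le C\theta$. Hence $\cE_{\rm tot}\le C\theta+2M_N^2\le C\theta$ at a time before $1$, and the energy does not increase.
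\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Keep $N$ and $\nu=a_N^{2.9}$ fixed, and let $N'\to\infty$. The initial vorticities converge to $\omg_0$ in $L^1$, and the initial velocities converge in $L^2$. By the well-posedness theory of \cite{GS}, the solutions converge to $u^\nu$. Thus $u^\nu$ is a Leray solution, and lower semicontinuity together with Proposition \ref{prop:diss} gives
\[
\nrm{u^\nu(1)}_{L^2}^2\le C\theta\le\varepsilon\nrm{u_0}_{L^2}^2
\]
if $\theta$ is small. Since $u^\nu$ is bounded for $t\ge s>0$, the energy equality holds on $[s,1]$. Also $\nrm{u^\nu(s)}_{L^2}\to\nrm{u_0}_{L^2}$ as $s\to0$, by weak continuity and the energy inequality. This proves \eqref{eq:main} with $\nu_k=a_{2k+1}^{2.9}$.
\end{proof}

\appendix

\section{Persistence of the empty annulus}\label{sec:gap}

\begin{lem}\label{lem:gap}
In Phase I, assume \eqref{eq:boot} and \eqref{eq:I}. Then \eqref{eq:gap} holds with $a^{2000}$ in place of $a^{1000}$.
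\end{lem}

\begin{proof}
Let $\varrho\in\{\rho_1,\rho_2\}$, $w=x-\hX$, $w'=y-\hX$ and $L=a^{-1/1000}$. We work on the annulus $\mathcal A=\{\varrho/4\le\sqrt R|w|\le4\varrho\}$. Put
\[
u^0=\sJ\cG(\cdot,\hX)+F,\qquad D_t=\rd_t+u^0\cdot\nb .
\]
Call a quantity \emph{small} if its supremum over $\mathcal A$ is $O_B(L^{-1/2})$ in $L^1_t$. By \eqref{eq:I} and $h\ge a^{0.4}/2$, the following are small:
\[
\frac\varrho h,\qquad\frac{\varrho^2}{h^3},\qquad\frac{|\dot{\hX}-V|}\varrho,\qquad L^{20}\Big(\varrho+\frac{\varrho^2}{h^2}+\frac a\varrho\Big),\qquad\cN .
\]
We construct a function close to $\log(\sqrt R|w|)$ whose derivative $D_t$ is small.

\step{The co-moving stream function.}
Split $b^\flat=b_1+b_2$, where $b_1=\chi(|w'|/4L\varrho)\,b^\flat$, and let $F_i=\sJ\cG b_i$. Then $|F_1|\preceq L\varrho$. For $W=V-F_1(\hX)$ define
\[
\Theta=\frac{W^r}{4R}(r^2+3R^2)(z-\hh)-\frac{W^z}2r^2,\qquad\text{so that}\qquad\sJ\Theta=W-\frac{W^r}{2R}w+O(|W||w|^2).
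\]
Let $\Phi=-G(\cdot,(R,-\hh))+\cG b_2-\Theta$, and set
\[
I=-\frac{2\pi}R\big(G(\cdot,\hX)+\Phi-\Phi(\hX)\big)+\frac32\log R+\log8-2 .
\]
By the choice of $W$, we have $\nb\Phi(\hX)=(-S'(R),0)$, where $S(R)=\frac R{4\pi}(\sigma+\frac32\log R+\log8-2)$. Also $|\nb^2\Phi|\preceq h^{-2}$. Hence, on $\mathcal A$,
\[
I=\log(\sqrt R|w|)+O_B\Big(\varrho+\frac{\varrho^2}{h^2}\Big),\qquad\nb I=\frac w{|w|^2}+O_B\Big(1+\frac\varrho{h^2}\Big),\qquad|\nb^2I|\preceq\varrho^{-2}.
\]
The field $u^0-\sJ\Theta-F_1$ is tangent to the level sets of $I$. Writing $\rd_t|_w$ for the time derivative at fixed $w$, we therefore have
\[
D_tI=\rd_t|_wI-\frac{W^r}{2R}+\nb I\cdot\big(F_1(x)-F_1(\hX)\big)+\text{small}.
\]

We claim that $\rd_t|_wI=\dot R/2R+\text{small}$. By homogeneity, $G(\hX+w,\hX)/R$ depends only on $w/R$. This term and $\frac32\log R$ contribute $\dot R/2R+O_B(\varrho/h)$.

The part of $\Phi$ that does not involve $b_2$ depends only on $(w,R,\hh)$. Its gradient at $w=0$ is $(-S'(R),0)$. Its Hessian has $R$-derivative $O_B(h^{-2})$, again by homogeneity, and $\hh$-derivative $O_B(h^{-3})$. Its contribution is thus $O_B(\varrho/h+\varrho^2h^{-3}(1+\cN))$, which is small.

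The part of $\Phi$ that involves $b_2$ has zero gradient at $w=0$. By \eqref{eq:weak} and \eqref{eq:K1}, the time derivative of its Hessian is bounded by a multiple $O_B(1)$ of
\[
1+\int_{\{|w'|\ge L\varrho\}}\big(1+|w'|^{-3}\big)\big(|u|+|\dot{\hX}|+\nu/\varrho\big)\,b\preceq(L\varrho)^{-2}+\frac{|\dot{\hX}|}{L\varrho}.
\]
Here we used $|u(y)|\le O_B(1)+C\int\omg^\sharp(y')|y-y'|^{-1}dy'$ and Fubini's theorem for $|w'|\le1$, and $\int b|u|\preceq1$ elsewhere. After multiplication by $\varrho^2$ this is small, and the claim follows.

Since $\dot R-W^r$ is small, \eqref{eq:K3} now gives
\[
D_tI=\int w^\perp\cdot\nb_w\Gamma(w,w')\,b_1(y)\,dy+\text{small},\qquad\Gamma=-\frac1{2\pi|w|^2}\Big(\log\frac{|w-w'|}{|w'|}+\frac{w\cdot w'}{|w'|^2}\Big).
\]

\step{Averaging the nearby background.}
Let $\kappa_0(|w|,|w'|)$ be a cutoff at scale $\varrho/L$. It vanishes where $\min(|w'|,\,||w|-|w'||)\le\varrho/L$, and equals $1$ where this minimum exceeds $2\varrho/L$. For fixed $w$, the set where $\kappa_0\ne1$ has area $O(\varrho^2/L)$. So it contributes $O_B(L^{-1/2})$ to the last integral.

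With $\varpi(w)=1/(2\pi|w|^2)$, define
\[
k(w,w')=\frac{\Gamma\,\kappa_0\,\chi(|w'|/4L\varrho)}{\varpi(w)-\varpi(w')},\qquad\mathcal Q=\int k(w,w')\,b^\flat(y)\,dy .
\]
For $j\le2$ we have $|\nb^jk|\lesssim L^{10}\varrho^{-j}$, and so $|\nb^j\mathcal Q|\preceq L^{12}\varrho^{2-j}$. Since $\Gamma$ is invariant under simultaneous rotations of $w$ and $w'$,
\[
\big(\varpi(w)w^\perp\cdot\nb_w+\varpi(w')w'^\perp\cdot\nb_{w'}\big)k=\kappa_0\,\chi\;w^\perp\cdot\nb_w\Gamma .
\]
At both points $x$ and $y$, the field $u^0-\dot{\hX}$ differs from the pure rotation by $O_B(1+\cN+L\varrho/h^2)$. The difference $u-u^0$ at $y$ contributes $O_B(L^{10}a/\varrho)$, by \eqref{eq:L1}. Therefore $D_t(I-\mathcal Q)$ is small.

\step{Iteration.}
Let $f$ be a smooth step function of $I-\mathcal Q$ whose transition zone $\mathcal T$ lies in $\{\varrho/2\le\sqrt R|w|\le2\varrho\}$, extended by constants outside $\mathcal A$. Then $|\nb^jf|\preceq\varrho^{-j}$ for $j\le2$. We claim that
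\begin{equation}\label{eq:iter}
\Big|\frac d{dt}\int f\omg'\Big|\le(\text{small})\int_{\mathcal T}\omg'\qquad\text{for }(\omg',\varrho)=(b,\rho_2)\text{ and }(\Omega,\rho_1),
\end{equation}
where we take $f=1$ inside the annulus and $f=0$ outside. The terms $D_tf$ and $\nu\Delta_*f$ are small, so only $\int\omg'(u-u^0)\cdot\nb f$ remains.

For $\omg'=b$, \eqref{eq:multi} gives the rate $a^{1.77}\rho_2^{-4}=a^{0.13}$.

For $\omg'=\Omega$, split $\Omega$ at $\sqrt R|w|=\rho_1/10$. The outer part has mass $O(\Lambda)$, and $\Lambda\le a^{0.89}$. By Taylor expansion, the velocity of the inner part differs from $\sJ\cG(\cdot,\hX)$ by $O_B(a^{1.77}\rho_1^{-3})$ on $\mathcal T$. This gives the rate $a^{0.01}$. For the action of the outer part on itself, we symmetrize the planar kernel in \eqref{eq:K3}. This gives the rate $O_B(\Lambda\rho_1^{-2})=O_B(a^{0.01})$. The remainder in \eqref{eq:K3} and the reflected kernel give less. This proves \eqref{eq:iter}.

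Finally, take $10^7$ consecutive transition zones. For $\Omega$ they go outward from $\rho_1/2$ to $\rho_1$, and for $b$ they go inward from $2\rho_2$ to $\rho_2$. At time $\tau_0$ the mass beyond each zone is at most $O_B(e^{-1/a_N})$, by Lemma \ref{lem:layer} and the choice of the supports of $g_j$. By \eqref{eq:iter}, each zone reduces the bound on the mass beyond it by a factor $O_B(L^{-1/2})\le a^{1/2500}$. The lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACJ} K. Abe, K. Choi, and I.-J. Jeong, \emph{Stability of Lamb dipoles for odd-symmetric and non-negative initial disturbances without the finite mass condition}, arXiv:2510.00539.

\bibitem{BCM} D. Benedetto, E. Caglioti, and C. Marchioro, \emph{On the motion of a vortex ring with a sharply concentrated vorticity}, Math. Methods Appl. Sci. 23 (2000).

\bibitem{BHP} M. P. Brenner, S. Hormoz, and A. Pumir, \emph{Potential singularity mechanism for the Euler equations}, Phys. Rev. Fluids 1 (2016).

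\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, and M. Sorella, \emph{Onsager critical solutions of the forced Navier--Stokes equations}, Commun. Pure Appl. Anal. 23 (2024).

\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023).

\bibitem{BuCM} P. Butt\`a, G. Cavallaro, and C. Marchioro, \emph{Vanishing viscosity limit for concentrated vortex rings}, arXiv:2209.02666.

\bibitem{CFQ} D. Cao, J. Fan, and G. Qin, \emph{Linear growth of the vorticity maximum for axisymmetric Euler flows without swirl}, arXiv:2511.03171.

\bibitem{CP} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.

\bibitem{Ch} S. Childress, \emph{Growth of anti-parallel vorticity in Euler flows}, Phys. D 237 (2008).

\bibitem{CJ} K. Choi and I.-J. Jeong, \emph{On vortex stretching for anti-parallel axisymmetric flows}, arXiv:2110.09079.

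\bibitem{CoJ} J. E. Colliander and R. L. Jerrard, \emph{Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation}, Int. Math. Res. Not. (1998).

\bibitem{DJMW} M. del Pino, R. Juneman, M. Musso, and J. Wei, \emph{Colliding Euler vortex rings and optimal vorticity growth}, arXiv:2612.10609.

\bibitem{DP} L. De Rosa and J. Park, \emph{No anomalous dissipation in two-dimensional incompressible fluids}, arXiv:2403.04668.

\bibitem{Dy} F. W. Dyson, \emph{The potential of an anchor ring. Part II}, Philos. Trans. Roy. Soc. London A 184 (1893).

\bibitem{EY} K. Egamberganov and Y. Yao, \emph{Growth estimates for axisymmetric Euler equations without swirl}, arXiv:2512.13456.

\bibitem{ELN} T. Elgindi, M. Lopes Filho, and H. Nussenzveig Lopes, \emph{Absence of anomalous dissipation for vortex sheets}, arXiv:2504.18523.

\bibitem{FS} H. Feng and V. \v{S}ver\'ak, \emph{On the Cauchy problem for axi-symmetric vortex rings}, Arch. Ration. Mech. Anal. 215 (2015).

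\bibitem{GS} T. Gallay and V. \v{S}ver\'ak, \emph{Remarks on the Cauchy problem for the axisymmetric Navier--Stokes equations}, Confluentes Math. 7 (2015).

\bibitem{JY} I.-J. Jeong and T. Yoneda, \emph{Vortex stretching and enhanced dissipation for the incompressible 3D Navier--Stokes equations}, Math. Ann. 380 (2021).

\bibitem{LJ} D. Lim and I.-J. Jeong, \emph{On the optimal rate of vortex stretching for axisymmetric Euler flows without swirl}, arXiv:2409.19497.

\bibitem{Ma} C. Marchioro, \emph{Bounds on the growth of the support of a vortex patch}, Comm. Math. Phys. 164 (1994).

\bibitem{Me} D. Meyer, \emph{Long time confinement of multiple concentrated vortices}, arXiv:2506.01477.

\bibitem{NoSe} C. Nobili and C. Seis, \emph{Renormalization and energy conservation for axisymmetric fluid flows}, arXiv:1906.07400.

\end{thebibliography}

\end{document}
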